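\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\F}{\mathbf{F}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\e}{\varepsilon}

\title{Word Maps on Unitary Groups\\ and Strong Convergence for One-Relator Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
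\maketitle

\begin{abstract}
We study the tuples of unitary matrices on which a free word $w\in\F_r$ is close to the identity in operator norm. We prove that for every $w$ there are such tuples, one in each $\U(n)^r$, which converge strongly to the regular representation of the one-relator group $G=\langle \F_r\mid w\rangle$. Thus the reduced $C^*$-algebra of every one-relator group is MF, and its $\mathrm{Ext}$ semigroup is not a group when $G$ is non-amenable. For $w=1$ these are theorems of Haagerup and Thorbj{\o}rnsen.

More generally, let $G$ be built from finite cyclic groups by amalgamations and HNN extensions along finitely generated free subgroups. We show that every sequence of unitary tuples converging to $G$ in trace becomes strongly convergent after a perturbation of negligible rank.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{The word map near the identity}

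Let $\F_r$ be the free group on $x_1,\ldots,x_r$. A tuple $U\in\U(n)^r$ is the same thing as a unitary representation of $\F_r$, and we write $U(f)$ for its value at an element $f$ of the group algebra $\C[\F_r]$. For $w\in\F_r$, the map $U\mapsto U(w)$ is the \textbf{word map} of $w$.

Magee and Puder \cite{MP} ask which algebraic properties of $w$ are visible in these maps. They show, for instance, that the pushforwards of the Haar measures determine the stable commutator length of $w$. Their results concern traces. As a further goal they point to operator norms, where the basic results deal with the free group itself. Voiculescu \cite{V91} proved that the normalized traces of words in independent Haar unitaries $U^{(n)}$ converge to the trace of the regular representation $\lambda_{\F_r}$. Collins and Male \cite{CM}, building on Haagerup and Thorbj{\o}rnsen \cite{HT}, proved that almost surely
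\[
\|U^{(n)}(f)\|\longrightarrow\|\lambda_{\F_r}(f)\|\qquad\text{for every } f\in\C[\F_r].
\]

In this paper we impose the relation $w=1$. The free group is then replaced by the one-relator group $G=\F_r/\langle\!\langle w\rangle\!\rangle$, whose regular representation $\lambda_G$ we regard also as a representation of $\F_r$. Our main theorem says that all the norms of $\lambda_G$ are visible in the word map, with no assumption on $w$. We write $\tr$ for the normalized trace.

\begin{thm}\label{thm:main}
Let $w\in\F_r$ and $G=\F_r/\langle\!\langle w\rangle\!\rangle$. There are tuples $U^{(n)}\in\U(n)^r$, $n\ge1$, such that for every $f\in\C[\F_r]$,
\begin{align}
\tr\, U^{(n)}(f)&\longrightarrow\langle\lambda_G(f)\delta_1,\delta_1\rangle,\label{eq:trace}\\
\|U^{(n)}(f)\|&\longrightarrow\|\lambda_G(f)\|.\label{eq:norm}
\end{align}
In particular, $\|U^{(n)}(w)-I\|\to0$.
\end{thm}

We call \eqref{eq:trace} \textbf{convergence in trace}, and \eqref{eq:trace} together with \eqref{eq:norm} \textbf{strong convergence}. A group admitting a sequence which converges to it in trace is called \textbf{hyperlinear}.

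\begin{rem}
One cannot ask for $U^{(n)}(w)=I$. There are non-abelian one-relator groups all of whose finite-dimensional representations have abelian image (see Section \ref{sec:examples}).
\end{rem}

A separable $C^*$-algebra is \textbf{MF} if it embeds in $\prod_nM_{d_n}(\C)/\bigoplus_nM_{d_n}(\C)$ for some sequence $(d_n)$. Haagerup and Thorbj{\o}rnsen proved that $C^*_r(\F_r)$ is MF, in order to show that the Brown--Douglas--Fillmore semigroup $\mathrm{Ext}(C^*_r(\F_r))$ is not a group for $r\ge2$. Both statements extend to all one-relator groups.

\begin{cor}\label{cor:ext}
The reduced $C^*$-algebra of every finitely generated one-relator group $G$ is MF. If $G$ is non-amenable, then $\mathrm{Ext}(C^*_r(G))$ is not a group.
\end{cor}

\subsection{Groups built along free subgroups}

Theorem \ref{thm:main} follows from a general statement, which turns convergence in trace into strong convergence.

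\begin{defn}
Let $\cC$ be the smallest class of groups which contains the finite cyclic groups, and contains $A*_MB$ and $A*_M$ whenever $A,B\in\cC$ and $M$ is a free group of finite rank. The trivial group counts as both cyclic and free.
\end{defn}

\begin{thm}\label{thm:general}
Let $G=\F_r/N$ belong to $\cC$, and let $U^{(n)}\in\U(d_n)^r$ converge to $G$ in trace. Then there are $V^{(n)}\in\U(d_n)^r$ which converge strongly to $G$ and satisfy
\[
\mathrm{rank}\big(V^{(n)}(x_i)-U^{(n)}(x_i)\big)=o(d_n)\qquad(1\le i\le r).
\]
In particular, $C_r^*(G)$ is MF for every hyperlinear $G\in\cC$.
\end{thm}

No separability, malnormality or quasiconvexity is required of the subgroups $M$. One-relator groups belong to $\cC$ by a refined form of the Magnus hierarchy, and they are hyperlinear by a recent theorem of Son \cite{Son}. These two results are stated in Section \ref{sub:onerel}. The proof of Theorem \ref{thm:general} uses neither of them.

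\subsection{More related work}

Beyond free groups, strongly convergent representations were constructed for limit groups by Louder and Magee \cite{LM}, and for groups which virtually embed in right-angled Artin groups by Magee and Thomas \cite{MT}. The latter theorem covers the one-relator groups which are virtually special. These include those with torsion, by the work of Wise, and those with negative immersions \cite{Lin}. According to two recent preprints \cite{O1,O2}, they include every one-relator group without Baumslag--Solitar subgroups. This approach produces genuine representations, so it is confined to residually finite groups.

There are also operator-algebraic constructions. Schafhauser \cite{Sch23} treats certain amalgams of amenable groups. Gao, Kunnawalkam Elayavalli, Manzoor and Patchell \cite{GKMP} treat doubles over separable subgroups. Gao, Kunnawalkam Elayavalli and Mj \cite{GKM} treat several kinds of extensions, among them some free-by-cyclic groups. Shulman \cite{Sh26} treats full amalgamated free products. The hierarchy of a one-relator group involves HNN extensions over non-amenable subgroups which need not be separable, and these methods do not address that situation. Son's theorem gives \eqref{eq:trace} for every one-relator group, with permutation matrices. It gives no upper bound on norms, not even on $\|U^{(n)}(w)-I\|$.

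Our proof borrows several ideas. Viewing matrix approximation as a lifting problem for the trace-kernel ideal is due to Schafhauser \cite{Sch20}. Lemma \ref{lem:homotopy} is a form of Shulman's homotopy lifting theorem \cite{Sh23}. The deformation in Lemma \ref{lem:tree} is that of Julg--Valette \cite{JV} and Pytlik--Szwarc \cite{PS}, and Thomsen \cite{Th} used a deformation of this kind to study extensions of $C^*_r(\F_r)$. Lemma \ref{lem:absorb} is in the spirit of Voiculescu's absorption theorem \cite{V76}. We prove all three lemmas in the form we need. The main new step is Proposition \ref{prop:step}, which lets us pass through a hierarchy of arbitrary depth.

\subsection{Overview of the proof and paper organization}

A sequence converging in trace violates the relations of $G$, and the norm bounds of $\lambda_G$, only on subspaces of negligible dimension. In Section \ref{sec:background} we restate the removal of these defects as a lifting problem in an ultraproduct. We solve it by induction, with $G$ acting on a tree and the problem already solved for the vertex groups.

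Inducing the solutions from the vertex groups gives an infinite-dimensional representation of $G$ with no defects. We join it by a path to the sum of the given tuple and a multiple of $\lambda_G$, so that the defects stay negligible along the way. Two obstacles arise. First, the two ends of an edge give two different solutions on the edge group. Second, the natural deformation induced from the edge group is not norm continuous at its starting point.

Section \ref{sec:trees} constructs a deformation for free groups with the properties needed to overcome both obstacles. Section \ref{sec:correct} shows how a path as above corrects its endpoint, and how the added copies of $\lambda_G$ can then be hidden inside the original matrices. Section \ref{sec:step} builds the path. The theorems are deduced in Section \ref{sec:proofs}. Sections \ref{sec:examples} and \ref{sec:open} contain examples and open problems.

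\subsection{Notations}

A \emph{tuple} in a unital $C^*$-algebra is an $r$-tuple of unitaries. It defines a $*$-homomorphism $f\mapsto U(f)$ on the full group $C^*$-algebra $C^*(\F_r)$. For $G=\F_r/N$ we put
\[
\kk=\ker\big(C^*(\F_r)\to C^*_r(G)\big),
\]
and call the elements $U(k)$, $k\in\kk$, the \emph{defects} of $U$. We write $\|a\|_2=\tr(a^*a)^{1/2}$, and $K(\cH)$ for the compact operators on $\cH$. A \emph{finite matrix} is a matrix with finitely many non-zero entries. Ideals are closed and two-sided.

\section{Background}\label{sec:background}

\subsection{Tempered representations}

A homomorphism $\rho$ from a group $H$ to the unitary group of a $C^*$-algebra is \textbf{tempered} if $\|\rho(f)\|\le\|\lambda_H(f)\|$ for all $f\in\C[H]$. Thus a tuple has no non-zero defects exactly when it defines a tempered representation of $G$. Temperedness is preserved by direct sums, by restriction to a subgroup, by induction, and by tensoring with an arbitrary unitary representation \cite[Appendices E and F]{BHV}.

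\subsection{Ultraproducts}

Fix positive integers $d_n$ and a free ultrafilter $\omega$ on $\mathbb N$. Let $Q$ be the $C^*$-algebra of bounded sequences $a_n\in M_{d_n}(\C)$, modulo those with $\lim_\omega\|a_n\|=0$. It has the trace $\tau(a)=\lim_\omega\tr(a_n)$ and the ideal
\[
J=\{a\in Q:\tau(a^*a)=0\}.
\]
The trace is faithful on $Q/J$. We fix a faithful unital representation of $Q$ on a Hilbert space $L$.

By polar decomposition, every unitary in $Q$ or in $Q/J$ is represented by unitary matrices. By taking principal logarithms of these matrices, every unitary $u\in Q$ can be written as $e^{iA}$ with $A=A^*\in Q$, and with $A\in J$ if $u-1\in J$.

A homomorphism $\varphi\colon G\to\U(Q/J)$ is \textbf{regular} if $\tau(\varphi(g))=0$ for all $g\ne1$. Since $\tau$ is faithful, we then have $\|\varphi(f)\|=\|\lambda_G(f)\|$ for every $f\in\C[G]$.

\begin{defn}
A group $G$ is \textbf{liftable} if, for all choices of $(d_n)$ and $\omega$, every regular homomorphism $G\to\U(Q/J)$ lifts to a tempered homomorphism $G\to\U(Q)$.
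\end{defn}

It is enough to find approximate lifts.

\begin{lem}\label{lem:diagonal}
Let $G=\F_r/N$ and let $u$ be a tuple in $Q$. Suppose that for every finite $\cF\subset\kk$ and every $\e>0$ there is a tuple $v\equiv u\pmod J$ with $\|v(k)\|<\e$ for all $k\in\cF$. Then there is a tuple $v\equiv u\pmod J$ with $v(\kk)=0$.
\end{lem}

\begin{proof}
Let $k_1,k_2,\ldots$ be dense in $\kk$. Choose $v^j$ for $\cF=\{k_1,\ldots,k_j\}$ and $\e=1/j$, and represent $u$ and $v^j$ by unitary matrices. Let $A_j$ be the set of $n\ge j$ such that $\|v^j_n(k_i)\|<1/j$ for $i\le j$ and $\|v_n^j(x)-u_n(x)\|_2<1/j$ for every generator $x$. Then $A_j\in\omega$. For $n\in A_1$, let $j(n)$ be the largest $j$ with $n\in A_j$. Then $j(n)\to\infty$ along $\omega$, and $v_n=v_n^{j(n)}$ represents the required tuple.
\end{proof}

\subsection{One-relator groups}\label{sub:onerel}

The first result we need refines the Magnus--Moldavanskii hierarchy. It is proved by Linton \cite{Lin}, following work of Masters; see also \cite[Section 2.2]{LN}.

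\begin{thm}[Magnus, Moldavanskii, Masters, Linton]\label{thm:hierarchy}
For every finitely generated one-relator group $G$ there are groups $G=G_0,G_1,\ldots,G_k$ such that $G_k$ is finite cyclic and each $G_i$ with $i<k$ is an HNN extension of $G_{i+1}$ over a free subgroup of finite rank. In particular, $G\in\cC$.
\end{thm}

\begin{thm}[Son {\cite[Theorem 1.1]{Son}}]\label{thm:son}
Every one-relator group is sofic. Consequently, for $G=\F_r/\langle\!\langle w\rangle\!\rangle$ there is a sequence of tuples of permutation matrices which converges to $G$ in trace.
\end{thm}

\section{Deforming Representations Along a Tree}\label{sec:trees}

\subsection{Rotations along geodesics}

Let a group $H$ act without inversions on a tree with vertex set $V$ and edge set $E$. Orient the edges $H$-invariantly, so that $e$ runs from $e^-$ to $e^+$, and fix a base vertex $o$. Let $v(e)$ be the endpoint of $e$ farther from $o$. This is a bijection $E\to V\setminus\{o\}$. Call $e$ \textbf{outward} if $v(e)=e^+$ and \textbf{inward} otherwise, and put $\epsilon(e)=1$ or $\epsilon(e)=-1$ accordingly. For $g\in H$ and $e\in E$ there are two cases.
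\begin{enumerate}
\item[(T1)] If $ge$ is not on the geodesic $[o,go]$, then $gv(e)=v(ge)$, this vertex is not on $[o,go]$, and $\epsilon(ge)=\epsilon(e)$.
\item[(T2)] If $ge$ is on $[o,go]$, then $gv(e)$ is the endpoint of $ge$ nearer to $o$, and $\epsilon(ge)=-\epsilon(e)$.
\end{enumerate}

For adjacent vertices $a,b$ and $\theta\in[0,\pi/2]$, let $R_\theta(a,b)$ be the unitary on $\ell^2(V)$ given by
\[
\delta_b\mapsto\cos\theta\,\delta_b+\sin\theta\,\delta_a,\qquad
\delta_a\mapsto\cos\theta\,\delta_a-\sin\theta\,\delta_b,
\]
which fixes the other basis vectors. Note that $R_\theta(b,a)=R_\theta(a,b)^{-1}$. For a geodesic $v_0,\ldots,v_\ell$ put
\[
c_\theta(v_0,v_\ell)=R_\theta(v_0,v_1)R_\theta(v_1,v_2)\cdots R_\theta(v_{\ell-1},v_\ell).
\]
Then $c_\theta$ is $H$-equivariant and $c_\theta(a,b)c_\theta(b,b')=c_\theta(a,b')$ for all vertices $a,b,b'$. So, writing $\lambda_V$ and $\lambda_E$ for the permutation representations,
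\[
\pi_\theta(g)=c_\theta(o,go)\,\lambda_V(g)
\]
is a unitary representation of $H$, and $\pi_0=\lambda_V$.

\begin{lem}\label{lem:tree}
\begin{enumerate}
\item The representation $\pi_{\pi/2}$ fixes $\delta_o$, and $\pi_{\pi/2}(g)$ maps $\epsilon(e)\delta_{v(e)}$ to $\epsilon(ge)\delta_{v(ge)}$. So $\pi_{\pi/2}\cong1\oplus\lambda_E$.
\item For $\theta<\pi/2$ and every $g\in H$ we have $\|\frac{d}{d\theta}\pi_\theta(g)\|\le 2/(1-\sin\theta)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $o=v_0,\ldots,v_\ell=go$ be the geodesic and write $c=c_\theta(o,go)$. At $\theta=\pi/2$, the operator $c$ maps $\delta_{v_\ell}$ to $\delta_{v_0}$, and maps $\delta_{v_j}$ to $-\delta_{v_{j+1}}$ for $j<\ell$. Together with (T1) and (T2), this proves the first item.

For the second, put $\xi_j=c_\theta(v_0,v_{j-1})\delta_{v_{j-1}}$ for $1\le j\le\ell$. Since $c_\theta(v_0,v_{j-1})$ fixes $\delta_{v_j}$, the product rule gives $\frac{dc}{d\theta}c^{-1}=A-A^*$, where $A\delta_{v_j}=\xi_j$ for $1\le j\le\ell$ and $A$ kills the other basis vectors. We have $\xi_1=\delta_{v_0}$ and $\xi_{j+1}=\cos\theta\,\delta_{v_j}+\sin\theta\,\xi_j$. Hence $\xi_j$ is supported on $v_0,\ldots,v_{j-1}$, and its coefficient at $v_i$ is at most $(\sin\theta)^{j-1-i}$ in absolute value. Schur's test gives $\|A\|\le1/(1-\sin\theta)$.
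\end{proof}

\subsection{A deformation for free groups}

The next lemma deforms two congruent representations of a free group to one and the same regular representation. It matters that the two paths differ only by finite matrices over $J$, and that the continuity is uniform over the group once we leave the starting point.

\begin{lem}\label{lem:free}
Let $M$ be free of finite rank, and let $\alpha,\beta\colon M\to\U(Q)$ be tempered homomorphisms which are congruent modulo $J$. There is a representation $\sigma$ of $M$ on $\delta_1^\perp\subset\ell^2(M)$, equivalent to a multiple of $\lambda_M$, and there are tempered representations $\rho^\alpha_s,\rho^\beta_s$ of $M$ on $\ell^2(M)\otimes L$, for $0\le s\le1$, with the following properties. They are given by matrices over $Q$ with finitely many non-zero entries in each row and column, and for $\gamma\in\{\alpha,\beta\}$:
\begin{enumerate}
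\item[(a)] $\rho_0^\gamma=\gamma\oplus(\sigma\otimes1)$ and $\rho_1^\gamma=\lambda_M\otimes1$.
\item[(b)] Each map $s\mapsto\rho_s^\gamma(m)$ is norm continuous on $[0,1]$. For every $s_0>0$ these maps, $m\in M$, are equicontinuous on $[s_0,1]$.
\item[(c)] $\rho_s^\alpha(m)-\rho_s^\beta(m)$ is a finite matrix over $J$, for all $s$ and $m$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\{y_i\}$ be a basis of $M$. We use the Cayley tree, with base vertex $1$ and edges running from $h$ to $hy_i$. Let $\sigma$ be the restriction of $\pi_{\pi/2}$ to $\delta_1^\perp$. The action on edges is free, so $\sigma$ is a multiple of $\lambda_M$ by Lemma \ref{lem:tree}.

For $h\ne1$ let $e_h$ be the edge with $v(e_h)=h$. Let $\Gamma$ be the diagonal unitary with entries $\Gamma_1=1$ and $\Gamma_h=\gamma(e_h^-)$, where the vertex $e_h^-$ is read as an element of $M$. For $0\le s\le\frac12$ put
\[
\rho_s^\gamma=\Gamma^*(\pi_\theta\otimes\gamma)\Gamma,\qquad\theta=\tfrac\pi2-\pi s.
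\]
This is tempered because $\gamma$ is. Since $\gamma((me_h)^-)^{-1}\gamma(m)\gamma(e_h^-)=1$, Lemma \ref{lem:tree}(1) gives $\rho_0^\gamma=\gamma\oplus(\sigma\otimes1)$. Property (b) on this interval follows from Lemma \ref{lem:tree}(2). Moreover,
\[
\rho_s^\gamma(m)=\rho_0^\gamma(m)+\Gamma^*\Big(\big(\pi_\theta(m)-\pi_{\pi/2}(m)\big)\otimes\gamma(m)\Big)\Gamma.
\]
The last term is a finite matrix whose entries are scalar multiples of values of $\gamma$. This gives (c) on this interval.

At $s=\frac12$ we have $\rho_s^\gamma=D(\lambda_M\otimes1)D^*$, where $D$ is diagonal with entries $D_h=\Gamma_h^{-1}\gamma(h)$. Explicitly, $D_h=\gamma(y_i)$ if the reduced word $h$ ends with the positive letter $y_i$, and $D_h=1$ otherwise. Write $\alpha(y_i)=e^{iA_i}$ and $\beta(y_i)=e^{iA_i}e^{iB_i}$, with $A_i\in Q$ and $B_i\in J$ self-adjoint. For $\frac12\le s\le1$ put $t=2-2s$. Let $D(s)$ be obtained from $D$ by replacing $\alpha(y_i)$ with $e^{itA_i}$, or $\beta(y_i)$ with $e^{itA_i}e^{itB_i}$, and set
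\[
\rho_s^\gamma=D(s)(\lambda_M\otimes1)D(s)^*.
\]
These representations are tempered and end at $\lambda_M\otimes1$. They satisfy (b) because $D(s)$ is norm continuous. The non-zero entries of $\rho_s^\gamma(m)$ are $D(s)_{mh}D(s)_h^*$. Such an entry equals $1$ whenever $h$ and $mh$ have the same last letter, which holds for all but finitely many $h$. The entries for $\alpha$ and for $\beta$ are congruent modulo $J$, and (c) follows.
\end{proof}

\section{Two Ways to Correct a Tuple}\label{sec:correct}

\subsection{Lifting along a path}

\begin{lem}[cf.\ \cite{Sh23}]\label{lem:homotopy}
Let $I$ be an ideal in a unital $C^*$-algebra $B$, and let $U_t$, $0\le t\le1$, be a norm continuous path of tuples in $B$. For every finite $\cF\subset C^*(\F_r)$ and every $\e>0$ there is a tuple $V\equiv U_1\pmod I$ such that
\[
\|V(f)\|\le\max\Big(\|U_0(f)\|,\ \sup_t\|U_t(f)+I\|\Big)+\e\qquad(f\in\cF).
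\]
\end{lem}

\begin{proof}
We may replace $B$ by the separable subalgebra generated by the path, and $I$ by its intersection with this subalgebra. Let $(h_j)$ be an approximate unit of $I$ which is quasicentral in $B$ \cite{Arv}. It defines a positive contraction $h$ in $B_\infty=\ell^\infty(B)/c_0(B)$, which commutes with $B$ and satisfies $hy=y$ for $y\in I$. So there is a unital $*$-homomorphism
\[
\Phi\colon C([0,1],B)\to B_\infty,\qquad g\otimes b\mapsto g(1-h)\,b.
\]
It vanishes on $C_0((0,1],I)$, and therefore
\[
\|\Phi(b)\|\le\max\Big(\|b(0)\|,\ \sup_t\|b(t)+I\|\Big).
\]
The image of $\Phi(b)$ in $(B/I)_\infty$ is the constant sequence $b(1)+I$.

For each generator $x$, apply $\Phi$ to the unitary $t\mapsto U_t(x)$. The result is a unitary represented by a sequence $V_j(x)\in U_1(x)+I$. For large $j$ we may replace $V_j(x)$ by its polar part, which lies in the same coset. Then $\limsup_j\|V_j(f)\|$ is the norm of $\Phi(t\mapsto U_t(f))$, so $V=V_j$ works for large $j$.
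\end{proof}

\subsection{Absorbing the regular representation}

\begin{lem}\label{lem:isometry}
Let $p\in J$ be a projection represented by projection matrices, and let $A\subset Q$ be a separable unital $C^*$-subalgebra. There is $z\in Q$ such that $z^*az=\tau(a)p$ for all $a\in A$.
\end{lem}

\begin{proof}
We claim that for each $q\ge1$ there is $c_q>0$ with the following property. If $k\le c_qd$ and $a_1,\ldots,a_q\in M_d(\C)$ are contractions, then there is an isometry $z\colon\C^k\to\C^d$ with $\|z^*a_iz-\tr(a_i)I\|\le1/q$ for all $i$.

Indeed, assume $k\ge1$ and choose $z$ at random according to the unitarily invariant measure. For a fixed unit vector $\xi$, the number $\langle a_iz\xi,z\xi\rangle$ has mean $\tr(a_i)$. By L\'evy's inequality on the sphere, it deviates from its mean by more than $1/(4q)$ with probability at most $Ce^{-cd/q^2}$, where $C,c>0$ are absolute constants. The unit sphere of $\C^k$ has a $\frac14$-net of size at most $9^{2k}$. The norm of an operator on $\C^k$ is at most $4$ times the maximal modulus of its quadratic form on this net. A union bound proves the claim.

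Now represent a dense sequence of the unit ball of $A$ by contractions, and let $k_n$ be the rank of $p_n$. Since $\lim_\omega k_n/d_n=0$, the largest $q_n\le n$ with $k_n\le c_{q_n}d_n$ exists for $\omega$-almost all $n$ and tends to infinity along $\omega$. Apply the claim to the first $q_n$ of these contractions, identifying $\C^{k_n}$ with the range of $p_n$, and extend the isometry by zero on the kernel of $p_n$.
\end{proof}

\begin{lem}\label{lem:absorb}
Let $G=\F_r/N$ and let $u$ be a tuple in $Q$ which lifts a regular homomorphism $G\to\U(Q/J)$. Put $\cH=\C\delta_o\oplus\ell^2(G)$, and let $U=u\oplus(\lambda_G\otimes1)$ act on $\cH\otimes L$. Let $V$ be a tuple of operators with $V(x)-U(x)\in K(\cH)\otimes J$ for each generator $x$. Then there is a tuple $v\equiv u\pmod J$ in $Q$ such that $\|v(k)\|\le\|V(k)\|$ for all $k\in\kk$.
\end{lem}

\begin{proof}
Note that $u(\kk)\subset J$. Choose a separable $C^*$-subalgebra $J_0\subset J$ which contains $u(\kk)$ and the matrix entries of all $V(x)-U(x)$, and is stable under left and right multiplication by the $u(x)^{\pm1}$. Then $K(\cH)\otimes J_0$ is stable under multiplication by $U$, and it contains $V(f)-U(f)$ for every $f\in C^*(\F_r)$.

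There is a projection $p\in J$ which acts as a unit on $J_0$. To see this, represent a strictly positive contraction of $J_0$ by positive contractions $y_n$, and let $p_n$ be the spectral projection of $y_n$ for $[\sqrt{\tr y_n}+1/n,\infty)$. Then $\tr p_n$ and $\|y_n-p_ny_n\|$ tend to zero along $\omega$.

Take $z$ from Lemma \ref{lem:isometry}, with $A$ generated by $u$ and $p$. Thus $z^*z=p$, and for $\gamma\in\F_r$ the element $z^*u(\gamma)z$ equals $p$ if $\gamma\in N$ and $0$ otherwise. Hence $u(\gamma)z=z$ for $\gamma\in N$, and $z_g=u(\gamma)z$ depends only on the image $g$ of $\gamma$ in $G$. Also $pz_g=0$, because $z_g^*pz_g=\tau(p)p=0$. Put $z_o=p$. Then $z_a^*z_b=\delta_{ab}\,p$ for all $a,b\in\{o\}\sqcup G$. So, with $e_{ab}$ denoting the matrix units, the formula
\[
j(e_{ab}\otimes y)=z_a\,y\,z_b^*
\]
defines a $*$-homomorphism $j\colon K(\cH)\otimes J_0\to J$.

We have $u(x)z_g=z_{xg}$, and $u(x)z_oy=z_ou(x)y$ for $y\in J_0$. The same holds for $x^{-1}$. Therefore $u(f)j(T)=j(U(f)T)$ for all $f$ and $T$, and, taking adjoints, $j(T)u(f)=j(TU(f))$. Expanding a product now shows that
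\[
v(f)=u(f)+j\big(V(f)-U(f)\big)
\]
is a unital $*$-homomorphism $C^*(\F_r)\to Q$. So it comes from a tuple, which is congruent to $u$ modulo $J$. For $k\in\kk$ we have $U(k)=e_{oo}\otimes u(k)$, so $j(U(k))=u(k)$ and $v(k)=j(V(k))$. The lemma follows.
\end{proof}

\section{The Inductive Step}\label{sec:step}

\begin{prop}\label{prop:step}
Let a finitely generated group $G$ act on a tree without inversions and with one orbit of edges. If the edge stabilizers are free of finite rank and the vertex stabilizers are liftable, then $G$ is liftable.
\end{prop}

The proof occupies this section. Write $G=\F_r/N$ and fix a regular homomorphism $\varphi\colon G\to\U(Q/J)$. We keep the notation of Section \ref{sec:trees} for the given tree. Throughout, $x$ denotes one of the generators, or its image in $G$.

\subsection{Inducing from the vertices}

Choose representatives $\bar v$ of the vertex orbits, and tempered lifts $\psi_{\bar v}$ of the restrictions of $\varphi$ to their stabilizers. For a vertex $v$ in the orbit of $\bar v$, choose $g_v\in G$ with $g_v\bar v=v$, and a unitary $u_v\in Q$ lifting $\varphi(g_v)$. Put
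\[
\eta(g,v)=u_{gv}\,\psi_{\bar v}\big(g_{gv}^{-1}gg_v\big)\,u_v^*.
\]
Then $\eta(gh,v)=\eta(g,hv)\eta(h,v)$, and $\eta(g,v)$ lifts $\varphi(g)$. The representation
\[
\Psi(g)(\delta_v\otimes\xi)=\delta_{gv}\otimes\eta(g,v)\xi
\]
on $\ell^2(V)\otimes L$ is equivalent to the sum of the representations induced from the $\psi_{\bar v}$. So it is tempered. Let $u$ be the tuple $u(x)=\eta(x,o)$, which lifts $\varphi$.

Fix an edge $e_0$ with stabilizer $M$. Its two ends give the homomorphisms
\[
\alpha(m)=\eta(m,e_0^+),\qquad\beta(m)=\eta(m,e_0^-)\qquad(m\in M).
\]
Both are tempered and both lift $\varphi|_M$. In general they are different.

\subsection{Passing from vertices to edges}

Choose $g_e\in G$ with $g_ee_0=e$, and put $\kappa(g,e)=g_{ge}^{-1}gg_e\in M$. For a representation $\rho$ of $M$, we realize the induced representation as
\[
\Ind\rho\,(g)(\delta_e\otimes\xi)=\delta_{ge}\otimes\rho(\kappa(g,e))\xi.
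\]
For an outward edge $e$ put $\gamma_e=\alpha$ and $X_e=\eta(g_e,e_0^+)$. For an inward edge put $\gamma_e=\beta$ and $X_e=\eta(g_e,e_0^-)$. In both cases $X_e$ lifts $\varphi(g_e)$. The cocycle identity gives
\begin{equation}\label{eq:gauge}
X_{xe}^*\,\eta(x,v(e))\,X_e=\gamma_e(\kappa(x,e))\qquad\text{if }\epsilon(xe)=\epsilon(e).
\end{equation}
For every $e$, the two sides of \eqref{eq:gauge} are congruent modulo $J$, since both lift $\varphi(\kappa(x,e))$.

Define a unitary $W\colon\ell^2(V)\otimes L\to(\C\delta_o\oplus\ell^2(E))\otimes L$ by
\[
W(\delta_o\otimes\xi)=\delta_o\otimes\xi,\qquad W(\delta_{v(e)}\otimes\xi)=\epsilon(e)\,\delta_e\otimes X_e^*\xi.
\]
On its target we consider the tuples
\[
\Lambda_\theta(x)=W\,\big(c_\theta(o,xo)\otimes1\big)\,\Psi(x)\,W^*\qquad(0\le\theta\le\pi/2),
\]
and the tuple $C$ given by
\[
C(x)(\delta_o\otimes\xi)=\delta_o\otimes u(x)\xi,\qquad
C(x)(\delta_e\otimes\xi)=\delta_{xe}\otimes\gamma_e(\kappa(x,e))\xi.
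\]
By (T1) and \eqref{eq:gauge}, the matrices $\Lambda_\theta(x)$ and $C(x)$ have the same column at $e$ unless $xe$ lies on $[o,xo]$. So
\[
S_\theta(x)=\Lambda_\theta(x)C(x)^*
\]
is a norm continuous path of unitaries, and $S_\theta(x)-1$ is a finite matrix over $Q$, supported on $o$ and the edges of $[o,xo]$.

By Lemma \ref{lem:tree}(1), $\Lambda_{\pi/2}(x)$ maps $\delta_o\otimes\xi$ to $\delta_o\otimes u(x)\xi$, and maps $\delta_e\otimes\xi$ to $\delta_{xe}\otimes X_{xe}^*\eta(x,v(e))X_e\xi$. Therefore
\begin{equation}\label{eq:Send}
S_{\pi/2}(x)-1\ \text{ is a finite matrix over }J.
\end{equation}

\subsection{A two-parameter family}

Let $\cH=\C\delta_o\oplus(\ell^2(E)\otimes\ell^2(M))$. We divide $\cH\otimes L$ into \emph{blocks}, indexed by $\{o\}\sqcup E$. For a finite set $Y$ of indices, let $p_Y$ be the projection onto the corresponding blocks. Let $B$ be the norm closure of the $*$-algebra of bounded operators on $\cH\otimes L$ with the following two properties:
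\begin{itemize}
\item the matrix in the standard basis of $\cH$ has entries in $Q$, with finitely many non-zero entries in each row and column;
\item there are finitely many non-zero blocks in each row of blocks and each column of blocks.
\end{itemize}
The algebra $B$ has the ideals
\[
\cI=K(\cH)\otimes J,\qquad
\cK=\overline{\textstyle\bigcup_Yp_YBp_Y},\qquad
\cJ=\{T\in B:T\cK\subset\cI\}.
\]
The $p_Y$ form an approximate unit of $\cK$. So $T\in\cJ$ if and only if $Tp_Y\in\cI$ for all $Y$, and $\cJ\cap\cK=\cI$.

Take $\sigma$, $\rho_s^\alpha$ and $\rho_s^\beta$ from Lemma \ref{lem:free}, and define tuples in $B$ by
\[
a_s=u\oplus\Ind\rho_s^\alpha,\qquad b_s=u\oplus\Ind\rho_s^\beta.
\]
The induced representations are tempered, so
\begin{equation}\label{eq:ab}
a_s(k)=b_s(k)=u(k)\oplus0\in\cI\qquad(k\in\kk).
\end{equation}
Let $P$ be the projection onto the blocks of the outward edges, and put
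\[
C_s(x)=a_s(x)P+b_s(x)(1-P).
\]
This is a unitary, since it maps each block unitarily onto a block and permutes the blocks.

Identify $\ell^2(E)$ with $\ell^2(E)\otimes\delta_1$, and extend $S_\theta(x)$ by the identity on $(\ell^2(E)\otimes\delta_1^\perp)\otimes L$. Our family is
\[
\Theta_{\theta,s}(x)=S_\theta(x)\,C_s(x),\qquad(\theta,s)\in\Omega=[0,\pi/2]\times[0,1].
\]
By Lemma \ref{lem:free}(a), $C_0=C\oplus(\Ind\sigma\otimes1)$, and so
\begin{equation}\label{eq:bottom}
\Theta_{\theta,0}=\Lambda_\theta\oplus(\Ind\sigma\otimes1).
\end{equation}
At the other end, the bijection $(e,m)\mapsto g_em$ identifies $\Ind\lambda_M$ with $\lambda_G$. By Lemma \ref{lem:free}(a) and \eqref{eq:Send},
\begin{equation}\label{eq:top}
\Theta_{\pi/2,1}\equiv u\oplus(\lambda_G\otimes1)\pmod{\cI}.
\end{equation}

Lemma \ref{lem:free}(b) shows that $\Theta_{\theta,s}(x)$ is norm continuous on the part of $\Omega$ where $s>0$. It need not be norm continuous at $s=0$, because $\kappa(x,e)$ may take infinitely many values. The key observation is that its \emph{defects} are norm continuous there.

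\begin{lem}\label{lem:continuous}
For every $k\in\kk$, the map $(\theta,s)\mapsto\Theta_{\theta,s}(k)$ takes values in $\cK$ and is norm continuous on all of $\Omega$.
\end{lem}

\begin{proof}
Let $\mathfrak B$ be the set of bounded functions $T\colon\Omega\to B$ such that $Tp_Y$ and $p_YT$ are norm continuous for every finite $Y$. Every continuous function $\Omega\to\cK$ is uniformly approximated by its compressions to the $p_Y$. It follows that $\mathfrak B$ is a $C^*$-algebra containing $C(\Omega,\cK)$ as an ideal. By the first part of Lemma \ref{lem:free}(b), the families $a$, $b$ and $\Theta$ are tuples in $\mathfrak B$.

Work modulo $C(\Omega,\cK)$. There $S(x)=1$. The commutators of $P$ with $a_s(x)$ and $b_s(x)$ involve only the blocks of the finitely many edges with $\epsilon(xe)\ne\epsilon(e)$. These commutators are therefore norm continuous $\cK$-valued functions. So in the quotient $P$ commutes with $a$ and $b$, and
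\[
\Theta(f)=a(f)P+b(f)(1-P)\qquad\text{for all }f\in C^*(\F_r).
\]
For $f=k$ the right hand side vanishes in the quotient, by \eqref{eq:ab}.
\end{proof}

\begin{lem}\label{lem:sides}
Let $k\in\kk$. Then $\Theta_{0,0}(k)=0$, and $\Theta_{\theta,s}(k)\in\cI$ whenever $s=0$ or $\theta=\pi/2$.
\end{lem}

\begin{proof}
The representation $\Ind\sigma$ is a multiple of $\lambda_G$, so \eqref{eq:bottom} gives $\Theta_{\theta,0}(k)=\Lambda_\theta(k)\oplus0$. Since $\Lambda_0=W\Psi W^*$ is tempered, the first claim follows.

Next let $s=0$. By Lemma \ref{lem:continuous}, $\Lambda_\theta(k)$ is a norm limit of its finite corners. So it is enough to show that its matrix entries lie in $J$, or equivalently that those of $W^*\Lambda_\theta(k)W$ do. Reducing entries modulo $J$ turns the tuple $W^*\Lambda_\theta W$ into $\pi_\theta\otimes\varphi$. This reduction is multiplicative on matrices with finitely many non-zero entries in each row and column. Hence the entries of $W^*\Lambda_\theta(f)W$ reduce to those of $(\pi_\theta\otimes\varphi)(f)$ for $f\in\C[\F_r]$, and by continuity for all $f\in C^*(\F_r)$. But $\pi_\theta\otimes\varphi$ is a tempered representation of $G$, because $\varphi$ is. So it kills $k$.

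Finally let $\theta=\pi/2$. By Lemma \ref{lem:free}(c), each block of $C_s(x)-a_s(x)$ is a finite matrix over $J$, so this difference lies in $\cJ$. Together with \eqref{eq:Send} this gives $\Theta_{\pi/2,s}\equiv a_s\pmod\cJ$. By \eqref{eq:ab} and Lemma \ref{lem:continuous}, we get $\Theta_{\pi/2,s}(k)\in\cJ\cap\cK=\cI$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:step}}

Fix a finite set $\cF\subset\kk$ and $\e>0$. By Lemma \ref{lem:continuous} and the compactness of $\Omega$, there is $s_0>0$ such that
\[
\|\Theta_{\theta,s_0}(k)-\Theta_{\theta,0}(k)\|<\e\qquad\text{for all $\theta$ and all }k\in\cF.
\]
Follow the family $\Theta$ along the two segments
\[
(0,s_0)\ \longrightarrow\ (\pi/2,s_0)\ \longrightarrow\ (\pi/2,1).
\]
This is a norm continuous path of tuples in $B$. Let $k\in\cF$. By Lemma \ref{lem:sides}, the defect at $k$ has norm less than $\e$ at the start of the path. It is within $\e$ of $\cI$ along the first segment, and it lies in $\cI$ along the second.

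Lemma \ref{lem:homotopy} and \eqref{eq:top} now give a tuple
\[
V\equiv u\oplus(\lambda_G\otimes1)\pmod\cI\qquad\text{with}\qquad\|V(k)\|\le2\e\quad(k\in\cF).
\]
Lemma \ref{lem:absorb} turns $V$ into a tuple $v\equiv u\pmod J$ in $Q$ with the same bounds. As $\cF$ and $\e$ were arbitrary, Lemma \ref{lem:diagonal} yields a tuple in $Q$ which lifts $\varphi$ and kills $\kk$. This is a tempered lift of $\varphi$. \qed

\section{Proofs of the Main Results}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:general}]
A cyclic group of finite order $q$ is liftable. Indeed, represent the image of a generator by unitary matrices, and move each eigenvalue to a nearest $q$-th root of unity. This does not change the class in $Q/J$, and every representation of a finite group is tempered. Groups in $\cC$ are finitely generated. So Proposition \ref{prop:step}, applied to Bass--Serre trees, shows by induction that every group in $\cC$ is liftable.

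Let $f_1,f_2,\ldots$ be dense in the unit ball of $C^*(\F_r)$, and put
\[
\Delta_n=\min_{V\in\U(d_n)^r}\Big(\sum_{i=1}^r\|V(x_i)-U^{(n)}(x_i)\|_2+\sum_{j\ge1}2^{-j}\,\big|\,\|V(f_j)\|-\|\lambda_G(f_j)\|\,\big|\Big).
\]
Let $\omega$ be any free ultrafilter. By \eqref{eq:trace}, the tuples $U^{(n)}$ define a regular homomorphism $\varphi\colon G\to\U(Q/J)$. A tempered lift $\psi$ satisfies
\[
\|\lambda_G(f)\|=\|\varphi(f)\|\le\|\psi(f)\|\le\|\lambda_G(f)\|.
\]
Representing the $\psi(x_i)$ by unitary matrices shows that $\lim_\omega\Delta_n=0$. Since $\omega$ is arbitrary, $\Delta_n\to0$. The minimizers $V^{(n)}$ therefore satisfy both \eqref{eq:trace} and \eqref{eq:norm}.

It remains to control the rank. Write $V^{(n)}(x_i)=U^{(n)}(x_i)e^{iA}$, with $A$ self-adjoint and $t=\|A\|_2\to0$. Replace by zero all eigenvalues of $A$ of modulus at most $\sqrt t$. The resulting matrix has rank at most $t\,d_n$. This changes $V^{(n)}(x_i)$ by at most $\sqrt t$ in operator norm, which does not affect strong convergence.

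Finally, by \eqref{eq:norm} the tuples $V^{(n)}$ define an embedding of $C^*_r(G)$ in $\prod M_{d_n}(\C)/\bigoplus M_{d_n}(\C)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:son} there are tuples of some sizes $D_j$ which converge to $G$ in trace. Choose $j(n)\to\infty$ so slowly that $D_{j(n)}=o(n)$. Form the direct sum of $\lfloor n/D_{j(n)}\rfloor$ copies of the $j(n)$-th tuple, and pad it with identity matrices to size $n$. This gives a sequence in $\U(n)^r$ which converges to $G$ in trace. Now apply Theorems \ref{thm:hierarchy} and \ref{thm:general}. The last assertion is \eqref{eq:norm} for $f=w-1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ext}]
Theorem \ref{thm:main} gives a unital embedding of $A=C^*_r(G)$ in $\prod M_n(\C)/\bigoplus M_n(\C)$. The rest is the standard argument used in \cite{HT}. This algebra sits inside the Calkin algebra of $\bigoplus_n\C^n$, so the embedding defines a class in $\mathrm{Ext}(A)$. If the class is invertible, the embedding has a unital completely positive lift \cite{Arv}. Its diagonal blocks are unital completely positive maps $A\to M_n(\C)$ which are asymptotically multiplicative and asymptotically isometric. So $A$ is quasidiagonal, and $G$ is amenable by Rosenberg's theorem \cite[Chapter 7]{BO}.
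\end{proof}

\section{Examples}\label{sec:examples}

\begin{itemize}
\item For $w=1$ we recover the theorem of \cite{HT} that $C^*_r(\F_r)$ is MF. Convergence in trace is available here from finite quotients, and the only probabilistic ingredient of the proof is Lemma \ref{lem:isometry}.

\item Let $w=(tat^{-1})\,a\,(tat^{-1})^{-1}a^{-2}$. Every finite quotient of $G$ is cyclic \cite{Bau}, and finitely generated linear groups are residually finite. So $U(w)=I$ forces $U(a)=I$, in every dimension. In contrast, $a$ has infinite order in $G$, and Theorem \ref{thm:main} gives tuples with $\|U^{(n)}(w)-I\|\to0$ for which the spectrum of $U^{(n)}(a)$ becomes dense in the unit circle.

\item Take $f=\sum_i(x_i+x_i^{-1})$. For every $w$, the tuples of Theorem \ref{thm:main} satisfy
\[
\Big\|\sum_{i=1}^r\big(U^{(n)}(x_i)+U^{(n)}(x_i)^*\big)\Big\|\longrightarrow\|\lambda_G(f)\|,
\]
the norm of the adjacency operator of the Cayley graph of $G$. For $w=1$ this is the value $2\sqrt{2r-1}$ discussed in \cite{MP}.

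\item Every fundamental group of a finite graph of finitely generated free groups lies in $\cC$. So its reduced $C^*$-algebra is MF whenever the group is hyperlinear. This applies to the mapping torus of every injective endomorphism of $\F_r$, as these groups are residually finite \cite{BS}.
\end{itemize}

\section{Some Open Problems}\label{sec:open}

\begin{enumerate}
\item Theorem \ref{thm:main} is an existence statement, and does not describe the typical tuple with $U(w)$ close to $I$. For which $w$ do Haar unitaries, conditioned on $\|U(w)-I\|<\e$, approach $\lambda_G$ strongly as $n\to\infty$ and then $\e\to0$?
\item If $G$ is a residually finite one-relator group, can one take $U^{(n)}(w)=I$ in Theorem \ref{thm:main}, along a subsequence of dimensions?
\item The proof gives no rate of convergence. How fast can $\|U^{(n)}(w)-I\|$ decay along a strongly convergent sequence?
\item Freeness of the edge groups is used only in Lemma \ref{lem:free}. Does Theorem \ref{thm:general} remain true if the edge groups may be arbitrary members of the class being defined?
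\end{enumerate}

\end{document}
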